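\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\PP{\mathbf P}
\def\QQ{\mathbf Q}
\def\XX{\mathbf X}
\def\YY{\mathbf Y}
\def\dd{\mathbf d}
\def\one{\mathbf 1}
\def\M{\mathcal M}
\def\K{\mathcal K}
\def\eps{\varepsilon}
\def\tchi{\widetilde\chi}
\def\dist{\operatorname{dist}}
\def\size{\operatorname{size}}
\def\step#1{\medskip\underline{#1}\par\nopagebreak\smallskip}

\title{Simplex multipliers of arbitrary length in the Lacey--Thiele range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $n$-linear multiplier of the simplex $\eta_1<\dots<\eta_n$, together with its maximal and variational versions, is bounded on $L^{p_1}\times\dots\times L^{p_n}$ whenever $1<p_j<\infty$ and $1/p_j+1/p_{j+1}<3/2$ for all $j$. The variation exponent is sharp up to the endpoint, and general phases are allowed. This extends theorems of Muscalu--Tao--Thiele (all $p_j=2$) and of Do--Muscalu--Thiele (all $p_j$ equal and larger than $3/2$).
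\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the iterated Fourier integrals studied by Muscalu, Tao and Thiele in \cite{biest}, \cite{simplex}. Given $\alpha\in(\R\setminus\{0\})^n$ and Schwartz functions $f_1,\dots,f_n$ on $\R$, put
\begin{equation}\label{X}
X_{u,v}(x)=\int_{u<\eta_1<\dots<\eta_n<v}\ \prod_{j=1}^n\widehat{f_j}(\eta_j)e^{2\pi i x\alpha_j\eta_j}\,d\eta .
\end{equation}
The simplex multiplier is $T_n^\alpha=X_{-\infty,\infty}$ and its maximal version is $M_n^\alpha=\sup_v|X_{-\infty,v}|$. Both are dominated by the $r$-variation
$$V^rX=\sup\Big(\sum_i|X_{u_i,v_i}|^r\Big)^{1/r},\qquad 0<r<\infty,$$
the supremum being over finite families of disjoint bounded intervals $(u_i,v_i)$. The main result of \cite{simplex} reads as follows.

\begin{theorem}
For $\alpha=(1,\dots,1)$, the operator $T^\alpha_n$ maps $L^2\times\dots\times L^2$ into $L^{2/n}$.
\end{theorem}

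It is observed in \cite{simplex} that the proof applies whenever no sum of consecutive entries of $\alpha$ vanishes. Do, Muscalu and Thiele \cite{dmt} later proved a variational estimate for $n=2$. Combining it with the variation norm Carleson theorem \cite{osttw} and with Lyons' extension theorem \cite{lyons}, they obtained the following, which is the strongest result for general $n$ that we know of.

\begin{theorem}\label{dmtth}
Let $\alpha=(1,\dots,1)$, $3/2<p<\infty$ and $r>\max(2,p')/n$. Then $V^rX$ maps $L^p\times\dots\times L^p$ into $L^{p/n}$.
\end{theorem}

More is known for small $n$. The operator $T_2^\alpha$ is essentially the bilinear Hilbert transform, which is bounded for $1/p_1+1/p_2<3/2$ by the work of Lacey and Thiele \cite{lt1}, \cite{lt2}. For $M_2^\alpha$ and $T_3^\alpha$ see \cite{bicarleson} and \cite{biest}. Our aim is to show that, for every $n$, it is enough to impose the Lacey--Thiele condition on each pair of neighbours. Throughout the paper,
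$$1<p_j<\infty,\qquad \frac1p=\frac1{p_1}+\dots+\frac1{p_n},\qquad b_j=\min\Big(\frac12,\,1-\frac1{p_j}\Big).$$

\begin{theorem}\label{mainth}
Let $n\ge1$. Assume that
\begin{equation}\label{pair}
\alpha_j+\alpha_{j+1}\ne0\quad\text{and}\quad\frac1{p_j}+\frac1{p_{j+1}}<\frac32\qquad(1\le j<n),
\end{equation}
and that
\begin{equation}\label{triple}
b_j+b_{j+1}+b_{j+2}>1\quad\text{whenever}\quad\alpha_j+\alpha_{j+1}+\alpha_{j+2}=0 .
\end{equation}
Then, for $1/r<b_1+\dots+b_n$,
\begin{equation}\label{mainest}
\|V^rX\|_p\lesssim\|f_1\|_{p_1}\cdots\|f_n\|_{p_n}.
\end{equation}
In particular $T_n^\alpha$ and $M_n^\alpha$ map $L^{p_1}\times\dots\times L^{p_n}$ into $L^p$.
\end{theorem}

For $\alpha=(1,\dots,1)$ condition \eqref{triple} is empty, and the cases $n=1,2$ are in \cite{osttw}, \cite{dmt}. For $n\ge3$ the threshold $3/2$ of Theorem \ref{dmtth} drops to $4/3$, and every second function may be taken in a space arbitrarily close to $L^1$.

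If all $p_j>3/2$, the only requirement is that $\alpha_j$ and $\alpha_j+\alpha_{j+1}$ never vanish. For $n=2$ this confirms a possibility raised in the introduction of \cite{dmt}; some such requirement is forced by the counterexamples of \cite{counter}. For general $n$ it proves Kesler's conjecture \cite[Conjecture 1]{kesler} that every ``semi-degenerate'' simplex multiplier satisfies some $L^p$ estimates.\footnote{Kesler treats $\alpha=(1,1,-2)$ and $(1,1,1,-2)$, and points out the relevance of Lyons' theorem to such operators. We do not claim to recover every exponent stated in \cite{kesler} for the second vector. We also do not consider $p_j=\infty$.}

The proof applies to more general symbols. Let $m_1,\dots,m_{n-1}$ be smooth off the diagonal of $\R^2$, with
\begin{equation}\label{mikhlin}
|\partial^\gamma m_j(\eta,\eta')|\le C_\gamma|\eta-\eta'|^{-|\gamma|}\quad\text{for all }\gamma .
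\end{equation}
The simplex corresponds to $m_j=1_{\eta<\eta'}$. For $n=2$ such operators were estimated in \cite{jams}, and for $\alpha=(1,1,1)$ by Jung \cite{jung}.

\begin{theorem}\label{symbolth}
Assume \eqref{pair} and \eqref{triple}. Then the operator
$$\int_{\R^n}\prod_{j=1}^{n-1}m_j(\eta_j,\eta_{j+1})\prod_{j=1}^n\widehat{f_j}(\eta_j)e^{2\pi i x\alpha_j\eta_j}\,d\eta$$
maps $L^{p_1}\times\dots\times L^{p_n}$ into $L^p$, with a bound depending on the symbols only through the constants $C_\gamma$.
\end{theorem}

These ranges are close to optimal.

\begin{proposition}\label{sharp}
{\rm(i)} If \eqref{mainest} holds, then $1/r\le b_1+\dots+b_n$.

{\rm(ii)} If the conclusion of Theorem \ref{symbolth} holds, then $1/p_j+1/p_{j+1}<3/2$ for all $j$, and \eqref{triple} holds with $\ge$ in place of $>$.

{\rm(iii)} If $T_n^\alpha$ is bounded on $L^{p_1}\times\dots\times L^{p_n}$, then each $T_2^{(\alpha_j,\alpha_{j+1})}$ is bounded on $L^{p_j}\times L^{p_{j+1}}$.
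\end{proposition}

Thus, if no sum of two or three consecutive $\alpha_j$ vanishes, the range in Theorem \ref{symbolth} is exact. In that case any further finite exponents for $T_n^\alpha$ would give a strong type bound for a bilinear Hilbert transform into some $L^s$ with $s\le2/3$. To our knowledge this is open; weak type bounds at $s=2/3$ were proved recently in \cite{diplinio}, \cite{hu}.

The proof has three stages. We first estimate a variation with \emph{smooth} frequency cutoffs, by induction on the number of functions. This quantity is defined pointwise in $x$, so the induction needs neither exceptional sets nor the ``delicate Bessel'' lemma of \cite{simplex}. We then pass to sharp cutoffs when $b_1+\dots+b_n\le1$, which forces $n\le3$, by factoring the triangular matrix of all the iterated integrals into smooth pieces. The remaining cases follow pointwise from the argument of Young \cite{young} and Lyons \cite{lyons}, as in \cite{dmt}.

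Several other ingredients are borrowed. The removal of a restriction on scales in Section \ref{secsmooth} follows an idea of \cite{biest}. The fact that at a given point only one tree of each level matters underlies the proof of Carleson's theorem without mass in \cite{dltt}, \cite{demeter}. Lemma \ref{base} is a pointwise relative of the embedding theorems in \cite{dt}, \cite{do}, \cite{uraltsev}.

Section \ref{secakns} recalls Young's argument and gives an application to AKNS systems. The symbol is decomposed in Section \ref{secdec}. In Section \ref{secred} the main theorems are reduced to two statements, proved in Sections \ref{secsmooth} and \ref{secshort}. Each of these relies on a lemma whose proof is deferred, to Sections \ref{secbase} and \ref{secpara} respectively. Section \ref{secsharp} contains the examples.

\section{Young's argument and AKNS systems}\label{secakns}

A function $w(u,v)\ge0$ is superadditive if $w(u,t)+w(t,v)\le w(u,v)$ for $u<t<v$. The variables may be real numbers or integers. The following lemma is classical \cite{young}, \cite{lyons}.

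\begin{lemma}\label{young}
Let $w$ be superadditive, let $\theta>1$, and let $Y_{u,v}$ be elements of a normed space with $\|Y_{u,v}-Y_{u,t}-Y_{t,v}\|\le w(u,v)^\theta$ for $u<t<v$. Then, for every partition $(t_i)$ of $[u,v]$,
$$\Big\|Y_{u,v}-\sum_iY_{t_i,t_{i+1}}\Big\|\le\kappa_\theta\,w(u,v)^\theta,\qquad\kappa_\theta=\sum_{k\ge1}\min(1,2/k)^\theta .$$
\end{lemma}

\begin{proof}
Among $k$ interior points there is one with $w(t_{i-1},t_{i+1})\le\min(1,2/k)\,w(u,v)$. Delete it and repeat.
\end{proof}

Consider now the system $y'=i\lambda Dy+Ny$ on $\R$, where $D$ is a constant diagonal matrix with distinct real entries $d_j$, and $N=(a_{jk})$ has entries in $L^2(\R)$ and zero diagonal. Question 2.1 of \cite{simplex} asks whether all solutions are bounded for almost every $\lambda$. For triangular $N$ a positive answer is announced there, and reduced to bounds for $M_n^\alpha$ whose proof is postponed. Theorem \ref{mainth} covers a larger class, which need not be nilpotent.

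\begin{corollary}
Suppose that for each $j\ne k$ at least one of $a_{jk},a_{kj}$ vanishes identically. Then, for almost every $\lambda\in\R$, every solution $y$ is bounded and $e^{-i\lambda Dt}y(t)$ has limits as $t\to\pm\infty$.
\end{corollary}

\begin{proof}
The function $z=e^{-i\lambda Dt}y$ solves $z'=Wz$ with $W_{jk}(t)=a_{jk}(t)e^{i\lambda(d_k-d_j)t}$. Hence $z(v)=(1+\sum_{k\ge1}U^k_{u,v})z(u)$, where
$$U^k_{u,v}=\int_{u<t_1<\dots<t_k<v}W(t_k)\cdots W(t_1)\,dt .$$
A product $W_{jk}(t_2)W_{kl}(t_1)$ vanishes unless $j,k,l$ are distinct. So the entries of $U^1$ and $U^2$ are sums of integrals \eqref{X}, with $x=\lambda$, to which Theorem \ref{mainth} applies with all $p_j=2$. By Fatou's lemma \eqref{mainest} extends to $L^2$ data. Let $w(u,v)=(V^{5/2}U^1)^{5/2}+(V^{5/4}U^2)^{5/4}$, the variations being taken inside $[u,v]$. For almost every $\lambda$ this is a bounded superadditive function. In particular $w(u,v)\to0$ when $u,v$ both tend to $+\infty$ or both to $-\infty$.

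We have $U^k_{u,v}-U^k_{u,t}-U^k_{t,v}=\sum_{0<j<k}U^j_{t,v}U^{k-j}_{u,t}$. For $k\ge2$ the sums $\sum_iU^k_{t_i,t_{i+1}}$ tend to zero with the mesh, since $W$ is locally integrable. By induction, Lemma \ref{young} gives $\|U^k_{u,v}\|\le c_kw(u,v)^{2k/5}$, where $c_1=c_2=1$ and $c_k=\kappa_{6/5}\sum_{0<j<k}c_jc_{k-j}$ for $k\ge3$. Comparison with the Catalan numbers shows that $c_k\le(4\kappa_{6/5})^k$. Thus $\sum_{k\ge1}\|U^k_{u,v}\|\to0$ at both ends of the line, and the claim follows.
\end{proof}

\section{Blocks and the decomposition of the symbol}\label{secdec}

Until Section \ref{secsharp} we assume \eqref{pair}, \eqref{triple} and $\|f_j\|_{p_j}=1$.\footnote{Implicit constants may depend on $n$, $\alpha$, the $C_\gamma$, and all exponents and auxiliary parameters. We write $z_\omega$ for the center of an interval $\omega$, $c\omega$ for its concentric dilate, $\one=(1,\dots,1)$ and $\tchi_I(x)=(1+\dist(x,I)/|I|)^{-1}$. The exponent $M$ may be taken arbitrarily large. $\M$ is the uncentered maximal operator and $\M_tf=(\M|f|^t)^{1/t}$. The spectrum of a function is the support of its Fourier transform.}

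A \emph{block} is a nonempty set $J\subseteq\{1,\dots,n\}$ of consecutive integers. Partitions of a block are always into blocks, listed from left to right. We write $\alpha_J$, $b_J$, $1/p_J$ for the sums of $\alpha_j$, $b_j$, $1/p_j$ over $J$. The inequality in \eqref{pair} is equivalent to $b_j+b_{j+1}>1/2$, and $b_j+1/p_j>1/2$ always holds. Therefore
\begin{equation}\label{bJ}
b_J>\max(1/2,\,1-1/p_J)\quad\text{if }|J|\ge2 .
\end{equation}
Call $J$ \emph{short} if $b_J\le1$ and \emph{long} otherwise. By our hypotheses, a short block has at most three elements and satisfies $\alpha_J\ne0$. Its sub-blocks are short.

For a bounded function $\varphi$ on $\R^J$ let
$$T^J[\varphi](x)=\int_{\R^J}\varphi(\eta)\prod_{j,j+1\in J}m_j(\eta_j,\eta_{j+1})\prod_{j\in J}\widehat{f_j}(\eta_j)e^{2\pi ix\alpha_j\eta_j}\,d\eta .$$

\begin{definition}
Let $L_1=10$ and $L_k=k(L_{k-1}+2)$. A smooth function $\varphi$ on $\R^J$ is adapted to a bounded interval $\tau$ if it is supported in the cube $(\frac12\tau)^J$ and $|\partial^\gamma\varphi|\le|\tau|^{-|\gamma|}$ for $|\gamma|\le L_{|J|}$. We put
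$$F_J(x,\tau)=\sup\{|T^J[\varphi](x)|:\ \varphi\text{ adapted to }\tau\}.$$
\end{definition}

Multiplying $\varphi$ by $e^{2\pi i(y-x)\alpha\cdot(\eta-z_\tau\one)}$ shows that
\begin{equation}\label{slow}
F_J(y,\tau)\lesssim(1+|\tau||x-y|)^{L_{|J|}}F_J(x,\tau).
\end{equation}

When decomposing a fixed block $J$ we may assume $\alpha_J\in\{0,1\}$, since a dilation of $x$ changes all norms by constants.

\begin{lemma}\label{dec}
Let $|J|\ge2$ and $\alpha_J\in\{0,1\}$. On $\R^J\setminus\R\one$, the function $1$ is a finite sum of expressions $\sum_\omega\mu_\omega$, where $\omega$ runs over the dyadic intervals and $\mu_\omega\ge0$ is smooth. Each expression comes with a number $\delta>0$, a partition $J_1,\dots,J_d$ of $J$ with $d\ge2$, intervals $\omega^1,\dots,\omega^d\subseteq3\omega$ of length $\delta|\omega|$, and an interval $\omega^0$ of length $C\delta|\omega|$, where $C\ge8$ is fixed. These have the following properties.

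{\rm(1)} $\mu_\omega$ is supported in $\prod_{i\ge1}(\frac12\omega^i)^{J_i}$. If $|\partial^\gamma\varphi|\le|\omega|^{-|\gamma|}$ on $(3\omega)^J$ for $|\gamma|\le L_{|J|}$, then
$$|T^J[\varphi\mu_\omega](x)|\lesssim\prod_{i=1}^dF_{J_i}(x,\omega^i).$$

{\rm(2)} If $\frac12\tau$ meets each of $\omega^1,\dots,\omega^d$, then $\tau$ contains $2\omega^1,\dots,2\omega^d$.

{\rm(3)} The $\delta|\omega|$-neighbourhood of the spectrum of $T^J[\mu_\omega]$ lies in $\frac12\omega^0$. If $\alpha_J=1$, then $\omega^0\subseteq3\omega$.

{\rm(4)} For each $\xi\in3\omega$ there is an index $i\ge1$ with $\xi\notin2\omega^i$. Say that $\omega$ is $\xi$-regular if there are two such indices, or one for which $J_i$ is long. If $\omega$ is not $\xi$-regular, then
$$\tfrac12|\omega^0|\le\dist(\alpha_J\xi,\omega^0)\lesssim|\omega|.$$
\end{lemma}

\begin{proof}
Let $\bar\eta$ be the mean of the coordinates of $\eta$, and let $\mu(\eta)=\psi(|\eta-\bar\eta\one|)\chi(\bar\eta)$. Here $\chi\in C_c^\infty(-1,1)$ and $\psi\in C_c^\infty(0,c)$ are nonnegative, the integer translates of $\chi$ sum to $1$, and so do the dyadic dilates of $\psi$. The functions $\mu((\eta-z_\omega\one)/|\omega|)$ then sum to $1$ off $\R\one$. For small $c$, on the support of $\mu$ we have $|\eta_j|<5/4$, and also $|\alpha\cdot\eta|<5/4$ if $\alpha_J=1$.

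Fix $\eta^*$ in this support. Let $J_1,\dots,J_d$ be the maximal blocks on which $j\mapsto\eta^*_j$ is constant, and let $y_1,\dots,y_d$ be the values taken. Then $d\ge2$ and $y_i\ne y_{i+1}$. Let $\delta$ be small, depending on $\eta^*$ and $\alpha$. By compactness, $\mu$ is a finite sum of nonnegative smooth pieces, each supported in one of the cubes $|\eta-\eta^*|_\infty<\delta/8$. Given a piece, define $\mu_\omega$ by the same rescaling as above. Center $\omega^i$ at $z_\omega+|\omega|y_i$ and $\omega^0$ at $\alpha_Jz_\omega+|\omega|\,\alpha\cdot\eta^*$, and take $C=8(1+\sum|\alpha_j|)$.

Property (3) is immediate for small $\delta$. So are (2) and the first assertion of (4), once $|y_1-y_2|\ge100\delta$. Suppose $\omega$ is not $\xi$-regular and write $\xi=z_\omega+|\omega|y$. Then $|y-y_{i'}|\le\delta$ for all indices $i'$ except one, say $i$, and $\alpha_{J_i}\ne0$ because $J_i$ is short. With $i'$ adjacent to $i$,
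$$\alpha\cdot\eta^*-\alpha_Jy=\alpha_{J_i}(y_i-y_{i'})+O(\delta).$$
This gives the rest of (4).

For (1), multiply $\varphi\mu_\omega$ by the $d-1$ factors $m_j$ which link different blocks $J_i$. By \eqref{mikhlin} the product is smooth at scale $|\omega|$. Expand it in a Fourier series on $\prod_i(\frac12\omega^i)^{J_i}$, and multiply by a tensor product of bumps supported in this cube and equal to $1$ on the support of $\mu_\omega$. The coefficient of index $k\in\Z^J$ is $O((1+|k|)^{-L_{|J|}})$. The corresponding operator factors, and is $O((1+|k|)^{dL_{|J|-1}})\prod_iF_{J_i}(x,\omega^i)$. The series converges by the choice of $L_{|J|}$.
\end{proof}

\section{Smooth variations and the main reduction}\label{secred}

Fix $A\ge1$ larger than all the finitely many numbers $3/\delta$ produced by Lemma \ref{dec}. Let $\eps>0$ be so small that \eqref{bJ}, and the inequality $b_J>1$ for long blocks, remain true with $(1-2\eps)b_J$ in place of $b_J$. Define
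$$\frac1{r_J}=(1-2\eps)b_J,\qquad\frac1{q_J}=\begin{cases}(1-\eps)b_J,&J\text{ short},\\1,&J\text{ long},\end{cases}\qquad\rho_J=\min(2,q_J).$$
Thus $\rho_J=2<q_J$ if $|J|=1$, and $\rho_J=q_J<2$ otherwise.

\begin{definition}
A finite family $\mathcal L$ of intervals is lacunary if the lengths of distinct members differ by a factor of at least $2$, and there is a point $\xi$ with $\frac12|\tau|\le\dist(\xi,\tau)\le A|\tau|$ for all $\tau\in\mathcal L$. We put
$$\sigma_J(x,\omega)=\sup_{\mathcal L}\Big(\sum_{\tau\in\mathcal L}F_J(x,\tau)^{\rho_J}\Big)^{1/\rho_J},\qquad S_J(x)=\sup_{(\omega_i)}\Big(\sum_i\sigma_J(x,\omega_i)^{q_J}\Big)^{1/q_J}.$$
Here $\mathcal L$ runs over the lacunary families of subintervals of $\omega$, and $(\omega_i)$ over the finite families of disjoint bounded intervals.
\end{definition}

We have $F_J\le\sigma_J\le S_J$, and these functions are lower semicontinuous in $x$. The main theorems will follow from the next two statements.

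\begin{theorem}\label{smooth}
For every block $J$ and all small $\eps$, one has $\|S_J\|_{p_J}\lesssim1$.
\end{theorem}

Let $X^J_{u,v}$ denote the integral \eqref{X} formed with the indices in $J$ only.

\begin{theorem}\label{short}
For every short block $J$ and all small $\eps$, one has $\|V^{r_J}X^J\|_{p_J}\lesssim1$.
\end{theorem}

Let $J=\{1,\dots,n\}$ and let $\varphi$ be a bump function with $\varphi(0)=1$. Then $|T^J[1]|=\lim_{t\to0}|T^J[\varphi(t\,\cdot)]|\lesssim S_J$. So Theorem \ref{smooth} implies Theorem \ref{symbolth}.

To deduce Theorem \ref{mainth} we use Chen's identity
\begin{equation}\label{chen}
X^J_{u,v}-X^J_{u,t}-X^J_{t,v}=\sum_{J',J''}X^{J'}_{u,t}X^{J''}_{t,v},
\end{equation}
where the sum is over the partitions of $J$ into two blocks. Fix $x$, and let $w_{J'}(u,v)$ be the $r_{J'}$-th power of the $r_{J'}$-variation of $X^{J'}$ inside $[u,v]$. Since $1/r_J=1/r_{J'}+1/r_{J''}$, H\"older's inequality shows that
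$$w=\sum_{J',J''}w_{J'}^{r_J/r_{J'}}w_{J''}^{r_J/r_{J''}}$$
is superadditive. If $J$ is long, Lemma \ref{young} applies with $\theta=1/r_J>1$. The sums $\sum_iX^J_{t_i,t_{i+1}}$ tend to zero with the mesh, so $|X^J_{u,v}|^{r_J}\lesssim w(u,v)$. Consequently
\begin{equation}\label{sew}
V^{r_J}X^J\lesssim\sum_{J',J''}V^{r_{J'}}X^{J'}\cdot V^{r_{J''}}X^{J''}.
\end{equation}
By H\"older's inequality and induction, Theorem \ref{short} extends to all blocks. Taking $J=\{1,\dots,n\}$ and $\eps$ so small that $r_J\le r$, we obtain Theorem \ref{mainth}.

\section{Proof of Theorem \ref{smooth}}\label{secsmooth}

For a single Schwartz function $f$, with $\alpha=1$, we write $F_f$, $\sigma_f$, $S_{f,q}$ for the quantities above, formed with inner exponent $2$ and outer exponent $q$. The case $|J|=1$ of the theorem is the following lemma, proved in Section \ref{secbase}.

\begin{lemma}\label{base}
If $1<p<\infty$ and $\max(2,p')<q<\infty$, then $\|S_{f,q}\|_p\lesssim\|f\|_p$.
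\end{lemma}

We also need two summation devices, familiar from atomic decompositions.

\begin{lemma}\label{sum}
{\rm(a)} Let $(I_R)_R$ be a family of dyadic intervals in a set $\Omega$ of finite measure, with $\sum_{I_R\subseteq I}|I_R|\le N|I|$ for every dyadic $I$. Let $H_R\ge0$ satisfy $\|H_R\|_t\lesssim|I_R|^{1/t}$ for all $1<t<\infty$, and $H_R\lesssim\tchi_{I_R}^M$ outside $3I_R$ for all $M$. Then $\|\sum_RH_R\|_s\lesssim N|\Omega|^{1/s}$ for $0<s<\infty$.

{\rm(b)} Let $0\le h\in L^1$, $\Omega_\nu=\{h>2^\nu\}$, $0<s_0<p<s_1<\infty$ and $c>0$. Suppose that the functions $Z_{\nu,\ell}\ge0$, $\nu\in\Z$, $\ell\ge0$, satisfy $\|Z_{\nu,\ell}\|_s\lesssim2^{\nu/p}2^{-c\ell}|\Omega_\nu|^{1/s}$ for $s=s_0,s_1$. Then $\|\sum Z_{\nu,\ell}\|_p\lesssim\|h\|_1^{1/p}$.
\end{lemma}

\begin{proof}
(a) Let $s>1$, $0\le g\in L^{s'}$ and $1<t<s'$. Then
$$\sum_R\int H_Rg\lesssim\sum_R|I_R|\inf_{I_R}\M_tg\le N\int_\Omega\M_tg\lesssim N|\Omega|^{1/s}\|g\|_{s'}.$$
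The second step applies the packing condition to the level sets of $\M_tg$. Now let $s\le1$. For a maximal dyadic $I\subseteq\Omega$, the function $\sum_{I_R\subseteq I}H_R$ has integral $O(N|I|)$ and is $O(N\tchi_I^M)$ outside $3I$. So its $s$-th power has integral $O(N^s|I|)$, and we sum over $I$.

(b) Put $Z_\nu=2^{-\nu/p}\sum_\ell Z_{\nu,\ell}$ and $\widetilde h=\sum_\nu2^\nu(Z_\nu^{s_0}+Z_\nu^{s_1})$. Then $\int\widetilde h\lesssim\sum2^\nu|\Omega_\nu|\lesssim\|h\|_1$, while
$$\sum_\nu2^{\nu/p}Z_\nu\le\sum_\nu2^{\nu/p}\min_{i=0,1}(2^{-\nu}\widetilde h)^{1/s_i}\lesssim\widetilde h^{1/p}.\qedhere$$
\end{proof}

A \emph{tile} is a rectangle $P=I_P\times\omega_P$ of area one with dyadic sides. Write $P\le P'$ if $I_P\subseteq I_{P'}$ and $3\omega_{P'}\subseteq3\omega_P$. The intervals $3\omega=2^k[l,l+3)$ fall into three \emph{grids}, according to $(-1)^kl$ modulo $3$. Both halves of such an interval belong to its grid, so two intervals of one grid are nested or disjoint. Two tiles whose time intervals meet are comparable exactly when the intervals $3\omega_P$, $3\omega_{P'}$ are nested.

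Let $\mathcal J$ be a family of blocks, including a singleton, for which the bound of Theorem \ref{smooth} is known. Put
$$h=\sum_{J\in\mathcal J}S_J^{p_J},\qquad\Omega_\nu=\{h>2^\nu\}.$$
Then $\|h\|_1\lesssim1$, and $h$ is positive and lower semicontinuous. The \emph{generation} of $P$ is the largest $\nu$ with $I_P\subseteq\Omega_\nu$. In this case $I_P$ contains a point where $S_J\lesssim2^{\nu/p_J}$ for all $J\in\mathcal J$. Hence the number
$$w(P)=\sum_{J\in\mathcal J}\Big(2^{-\nu/p_J}\inf_{x\in I_P}\sigma_J(x,3\omega_P)\Big)^{q_J}$$
is at most a constant $C_0$. By \eqref{slow}, each infimum is comparable to the value at any point of $I_P$. Within a generation, $P\le P'$ implies $w(P)\ge w(P')$.

For $\ell\ge0$ let $\PP_{\nu,\ell}$ consist of the tiles of generation $\nu$ with $2^{-\ell-1}<w(P)/C_0\le2^{-\ell}$. Its maximal elements $R$ are called \emph{tops}, and we write $\xi_R=z_{\omega_R}$. Every tile of $\PP_{\nu,\ell}$ lies below a top, since $|\Omega_\nu|<\infty$. Finally, put
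$$\lambda_J=2^{\nu/p_J}2^{-\ell/q_J},\qquad\PP_{\nu,\ell}(x,\xi)=\{P\in\PP_{\nu,\ell}:x\in I_P,\ \xi\in3\omega_P\}.$$

\begin{lemma}\label{forest}
{\rm(a)} Any family of pairwise incomparable tiles in $\PP_{\nu,\ell}$ satisfies $\sum_P1_{I_P}\lesssim2^\ell$. In particular this holds for the tops.

{\rm(b)} Let $J\in\mathcal J$. If each member of a lacunary family $\mathcal L$ lies in $3\omega_P$ for some $P\in\PP_{\nu,\ell}(x,\xi)$, then $\|F_J(x,\tau)\|_{\ell^{\rho_J}(\tau\in\mathcal L)}\lesssim\lambda_J$.
\end{lemma}

\begin{proof}
(a) Take finitely many of the tiles whose time intervals share a point. Their intervals $3\omega_P$ form three disjoint families. Choose $x'$ in the shortest $I_P$ with $h(x')\le2^{\nu+1}$. Then $\sum_Pw(P)\le3\sum_J(2^{-\nu/p_J}S_J(x'))^{q_J}\lesssim1$.

(b) The finitely many intervals $3\omega_P$ involved all contain $\xi$, so at most three are maximal. For these, $\sigma_J(x,3\omega_P)\lesssim\lambda_J$.
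\end{proof}

We now carry out the induction. Fix $J$ with $|J|\ge2$ and $\alpha_J\in\{0,1\}$, and write $q=q_J$. Let $\mathcal J$ consist of the proper sub-blocks of $J$, \emph{with their exponents defined by $\eps/2$ instead of $\eps$}. Fix one of the expressions in Lemma \ref{dec}, and put
$$\lambda=\prod_{i=1}^d\lambda_{J_i}=2^{\nu/p_J}2^{-\beta\ell}.$$
If all $J_i$ are short then $\beta=(1-\eps/2)b_J$, and otherwise $\beta>1$. In either case $\beta>1/q$.

Take a Schwartz function of integral one with spectrum in $[-\delta,\delta]$, and let $\chi_I$ be the convolution of $1_I$ with its $L^1$-normalized dilate to scale $|I|$. For each dyadic length these functions sum to $1$. For $\varphi$ adapted to an interval $\tau$, define
$$\phi_P^\varphi=\chi_{I_P}T^J[\varphi\mu_{\omega_P}],\qquad\phi_P=\chi_{I_P}T^J[\mu_{\omega_P}],\qquad c_P=\prod_{i=1}^dF_{J_i}(z_{I_P},\omega_P^i).$$
The contribution of our expression to $T^J[\varphi]$ is the absolutely convergent sum $\sum_P\phi^\varphi_P$. By Lemma \ref{dec}(2),
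\begin{equation}\label{vanish}
\phi_P^\varphi=0\quad\text{unless }2\omega_P^1,\dots,2\omega_P^d\subseteq\tau .
\end{equation}
Lemma \ref{dec}(1), applied to $1$, $\varphi$ and $\varphi-\varphi(\xi\one)$, together with \eqref{slow}, gives
\begin{gather}
|\phi_P|+|\phi_P^\varphi|\lesssim c_P\tchi_{I_P}^M,\label{decay}\\
|\phi_P^\varphi-\varphi(\xi\one)\phi_P|\lesssim\frac{|\omega_P|}{|\tau|}\,c_P\tchi_{I_P}^M\quad\text{if }\xi\in3\omega_P\text{ and }\delta|\omega_P|\le|\tau|.\label{freeze}
\end{gather}
Tiles with $w(P)=0$ have $c_P=0$ and can be ignored. The spectrum of $\phi_P$ lies in $\frac12\omega_P^0$.

Call $P$ $\xi$-regular if $\omega_P$ is. For all $x,\xi$ we have
\begin{equation}\label{c}
\sum_{P\in\PP_{\nu,\ell}(x,\xi)}c_P^2\lesssim\lambda^2,\qquad\sum_{\substack{P\in\PP_{\nu,\ell}(x,\xi)\\ \xi\text{-regular}}}c_P\lesssim\lambda .
\end{equation}
Indeed, $c_P\sim\prod_iF_{J_i}(x,\omega_P^i)$, and the $i$-th factor is $O(\lambda_{J_i})$. There are at most three tiles of each scale, so any finitely many of the $\omega_P^i$ with $\xi\notin2\omega_P^i$ form three lacunary families. Over these tiles the $i$-th factor has $\ell^{\rho_{J_i}}$ norm $O(\lambda_{J_i})$, by Lemma \ref{forest}(b). Since $\rho_{J_i}\le2$, and $\rho_{J_i}=1$ for long $J_i$, \eqref{c} follows from Lemma \ref{dec}(4) and Cauchy--Schwarz.

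Fix $\nu,\ell$ and a finite set $\QQ\subseteq\PP_{\nu,\ell}$. Define
$$G(x,\tau)=\sup_{\varphi\text{ adapted to }\tau}\Big|\sum_{P\in\QQ}\phi_P^\varphi(x)\Big|,\qquad W_t(x)=\sup_{(\tau_i)\text{ disjoint}}\Big(\sum_iG(x,\tau_i)^t\Big)^{1/t}.$$
We claim that, uniformly in $\QQ$,
\begin{equation}\label{claim}
\|W_q\|_s\lesssim\lambda2^{\beta'\ell}|\Omega_\nu|^{1/s}\quad\text{for all }\beta'>1/q\text{ and }0<s<q'.
\end{equation}
This suffices. A lacunary family has bounded overlap, and so splits into $O(1)$ disjoint families. As $\rho_J=q$, it follows that $S_J(x)\lesssim\sup\|F_J(x,\tau_i)\|_{\ell^q}$, the supremum being over disjoint families. Our choice of $\eps$ gives $p_J<q'$. We may therefore take $\beta'<\beta$, apply Lemma \ref{sum}(b), and remove the finiteness of $\QQ$ by Fatou's lemma.

\step{Estimates for $W_1$.}

We first show that
\begin{equation}\label{W1}
\|W_1\|_s\lesssim\lambda2^\ell|\Omega_\nu|^{1/s},\qquad0<s<\infty .
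\end{equation}
Split $\QQ$ into sets $\QQ_R$, indexed by the tops, with $P\le R$ for $P\in\QQ_R$. Let $H_R$ be the function $W_1$ formed with $\QQ_R$. Note that $\xi_R\in3\omega_P$ for $P\in\QQ_R$. In this step ``regular'' means $\xi_R$-regular.

Consider disjoint intervals $\tau_i$. By \eqref{vanish}, each tile contributes to at most one of them. An irregular tile has $\xi_R\in2\omega_P^j$ for some $j\ge1$, so it contributes only to the interval containing $\xi_R$. For that interval we use \eqref{freeze} with $\xi=\xi_R$; the errors form a geometric series over the scales. Therefore
$$H_R\lesssim\sum_{\substack{P\in\QQ_R\\ \text{regular}}}c_P\tchi_{I_P}^M+\sup_k\Big|\sum_{j\le k}u_j\Big|+\lambda\tchi_{I_R}^M,\qquad u_j=\sum_{\substack{P\in\QQ_R\text{ irregular}\\|\omega_P|=2^j}}\phi_P .$$
Let $1<t<\infty$. By duality and the maximal theorem, the $L^t$ norm of the first term is controlled by that of $\sum_{\text{regular}}c_P1_{I_P}$. By \eqref{c} this is $O(\lambda|I_R|^{1/t})$.

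By Lemma \ref{dec}(4), the spectrum of $u_j$ lies in $\{\zeta:|\zeta-\alpha_J\xi_R|\sim2^j\}$. After splitting $j$ into finitely many residue classes, the partial sums are smooth frequency truncations of the full sum, so they are dominated by its maximal function. Moreover $|u_j|\lesssim\M(\sum_{P\in\QQ_R,\,|\omega_P|=2^j}c_P1_{I_P})$. The Littlewood--Paley and Fefferman--Stein inequalities and \eqref{c} bound the $L^t$ norm of the second term by $O(\lambda|I_R|^{1/t})$.

Outside $3I_R$ we have $H_R\lesssim\lambda\sum_{I\subseteq I_R}\tchi_I^M\lesssim\lambda\tchi_{I_R}^M$. Lemmas \ref{forest}(a) and \ref{sum}(a) now give \eqref{W1}.

This proves \eqref{claim} for long $J$. From now on $J$ is short, so $\alpha_J=1$ and $1<q<2$. Put $g=\sum_{P\in\QQ}\phi_P$ and fix $t>2$.

\step{Estimates for $g$.}

We show that
\begin{equation}\label{g}
\|g\|_2\lesssim\lambda2^{\ell(1-1/t)}|\Omega_\nu|^{1/2}.
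\end{equation}
Let $f$ be a Schwartz function. By \eqref{decay}, for $x\in I_P$ the Fourier transform of $\phi_P(x+\cdot)$ is $O(c_P|I_P|)$ times a function adapted to $\omega_P^0$. Hence
$$|\langle f,g\rangle|\lesssim\int_{\Omega_\nu}\ \sum_{P\in\QQ,\ x\in I_P}c_PF_f(x,\omega_P^0)\,dx .$$
Fix $x$ and consider the tiles in this sum with $2^j<\sigma_f(x,3\omega_P)\le2^{j+1}$. By Lemma \ref{forest}(a) and the definition of $S_{f,t}$, the number of minimal intervals among their $3\omega_P$ is
$$O\big(\min(2^\ell,\,2^{-jt}S_{f,t}(x)^t)\big).$$
Choose a point $\xi$ in each minimal interval. Every tile under consideration belongs to one of the corresponding sets $\PP_{\nu,\ell}(x,\xi)$.

Fix one $\xi$. The $\xi$-regular tiles contribute $O(\lambda2^j)$ by \eqref{c}. For the others, the intervals $\omega_P^0$ form three lacunary families by Lemma \ref{dec}(4), and they lie in at most three maximal intervals $3\omega_P$. So the numbers $F_f(x,\omega_P^0)$ have $\ell^2$ norm $O(2^j)$, and these tiles also contribute $O(\lambda2^j)$. The integrand is thus at most a constant times
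$$\lambda\sum_j2^j\min(2^\ell,\,2^{-jt}S_{f,t}(x)^t)\lesssim\lambda2^{\ell(1-1/t)}S_{f,t}(x).$$
Lemma \ref{base} with $p=2$ gives \eqref{g}.

\step{Estimates for $G$.}

We next show that, for all $x$ and $\tau$,
\begin{equation}\label{G}
G(x,\tau)\lesssim F_g(x,\tau)+\lambda(1+\ell).
\end{equation}
Let $\varphi$ be adapted to $\tau$, and let $\Lambda$ be the linear Fourier multiplier with symbol $\zeta\mapsto\varphi(\zeta\one)$. Then $|\Lambda g(x)|\lesssim F_g(x,\tau)$, so it is enough to estimate $\sum_{P\in\QQ}|\phi_P^\varphi-\Lambda\phi_P|$.

Suppose first that $\delta|\omega_P|\le|\tau|$. We compare both terms with $\varphi(z_{\omega_P}\one)\phi_P$. For $\phi_P^\varphi$ we use \eqref{freeze}. For $\Lambda\phi_P$, the symbol $\varphi(\zeta\one)-\varphi(z_{\omega_P}\one)$, smoothly cut off near $3\omega_P$, has kernel $O(|\omega_P|^2|\tau|^{-1}(1+|\omega_P||y|)^{-10})$. Hence
$$|\phi_P^\varphi-\Lambda\phi_P|\lesssim\lambda\frac{|\omega_P|}{|\tau|}\tchi_{I_P}^2 .$$
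Both terms vanish unless $3\omega_P$ meets $\tau$. By Lemma \ref{forest}(a), the number of such tiles with a given time interval is $O(\min(|\tau|/|\omega_P|,2^\ell))$. Their total contribution is $O(\lambda\sum_{k\ge0}\min(1,2^{\ell-k}))=O(\lambda(1+\ell))$.

Suppose next that $\delta|\omega_P|>|\tau|$. Then $\phi_P^\varphi=0$, and $\Lambda\phi_P=0$ unless $\tau$ meets $\frac12\omega_P^0$. In the latter case $z_\tau\in\omega_P^0\subseteq3\omega_P$, so $P$ is $z_\tau$-regular by Lemma \ref{dec}(4). Since $|I_P|\le1/|\tau|$,
$$|\Lambda\phi_P(x)|\lesssim c_P\int_{I_P}\frac{|\tau|\,dy}{(1+|\tau||x-y|)^2}.$$
By the second inequality in \eqref{c}, at the points $(y,z_\tau)$, these terms sum to $O(\lambda)$. This proves \eqref{G}.

\step{Estimates for $W_q$.}

Define $\theta\in(0,1)$ by $1/q=1-\theta+\theta/t$. By \eqref{G}, each $\tau_i$ satisfies $G(x,\tau_i)\lesssim\lambda(1+\ell)$ or $G(x,\tau_i)\lesssim F_g(x,\tau_i)$. H\"older's inequality in $i$ gives
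$$W_q\lesssim(\lambda(1+\ell))^{1-1/q}\,W_1^{1/q}+W_1^{1-\theta}S_{g,t}^\theta .$$
The first term obeys \eqref{claim} by \eqref{W1}. For the second, note that $\theta/2<1/q'<1/s$. So we may use H\"older's inequality with $S_{g,t}$ in $L^2$. By Lemma \ref{base}, \eqref{W1} and \eqref{g},
$$\|W_1^{1-\theta}S_{g,t}^\theta\|_s\lesssim\lambda2^{\ell(1-\theta/t)}|\Omega_\nu|^{1/s}.$$
As $t\to2$ we have $1-\theta/t\to1/q$. This proves \eqref{claim}, and with it Theorem \ref{smooth}.

\section{Proof of Theorem \ref{short}}\label{secshort}

We take $m_j=1_{\eta<\eta'}$. Discarding the other indices, we may assume that all blocks are short, so $n\le3$. Fix $0<\delta_0<1/100$ with $8\delta_0\sum|\alpha_j|\le|\alpha_J|$ for all $J$. Fix an integer $K\geq 1$ with $2^{1/K}<1+\delta_0$, and put $t_k=2^{k/K}$. The following lemma, proved in Section \ref{secpara}, will handle a single top.

\begin{lemma}\label{para}
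Let $\psi\in C_c^\infty(-1,1)$ have mean zero and let $\psi_k(x)=t_k\psi(t_kx)$. For sequences of functions $g^1,\dots,g^d$ and integers $a<b$, put
$$\Pi_{a,b}=\sum_{a\le k_1<\dots<k_d<b}\ \prod_{i=1}^d\psi_{k_i}*g^i_{k_i}.$$
Then $\|V^r\Pi\|_{s/d}\lesssim\prod_i\|g^i\|_{L^s(\ell^\rho)}$ for $3\le s<\infty$, provided that either $d=1$, $1<\rho\le2$, $r>\rho$, or $d\in\{2,3\}$, $\rho=2$, $r>1$.
\end{lemma}

\step{The factorization.}

We use upper triangular matrices indexed by $0,\dots,n$. The entry in position $(i-1,l)$ is labelled by the block $J=\{i,\dots,l\}$. Let $\XX_{u,v}$ have ones on the diagonal and entries $X^J_{u,v}$, and let $\XX_u=\XX_{-\infty,u}$. Then \eqref{chen} says that $\XX_{u,v}=\XX_u^{-1}\XX_v$.

Call a family $\mathbf Z_{u,v}(x)$ of such unipotent matrices \emph{controlled} if $\|V^{r_J}Z^J\|_{p_J}\lesssim1$ for every $J$. The $J$-entry of a product or an inverse is a linear combination of products of entries over partitions of $J$. Since $1/r_J$ and $1/p_J$ are additive, products and inverses of controlled families are controlled.

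Fix a smooth probability density $\vartheta$ supported in $(1-\delta_0,1+\delta_0)$, and define the unipotent matrices
$$\YY(u,t)=\int\XX_{u+ty}\,\vartheta(y)\,dy .$$
Given $u<v$, let $t$ be the largest $t_k$ not exceeding $(v-u)/2$. Then
\begin{equation}\label{fact}
\XX_{u,v}=\big[\XX_u^{-1}\YY(u,t)\big]\,\big[\YY(u,t)^{-1}\YY(v,-t)\big]\,\big[\XX_v^{-1}\YY(v,-t)\big]^{-1}.
\end{equation}

Suppose two such averages $\YY,\YY'$ involve only points $z$ of an interval $[z_0,z_1]$. Writing $\XX_z=\XX_{z_0}\XX_{z_0,z}$, we see that $\XX_{z_0}$ cancels in $\YY^{-1}\YY'$. So this matrix is unchanged when each $\widehat{f_j}$ is multiplied by a bump $\chi$ equal to $1$ on $[z_0,z_1]$. After that modification, the $J$-entry of $\YY(u,t)$ is $T^J[\varphi]$, with the smooth symbol
$$\varphi(\eta)=\prod_{j\in J}\chi(\eta_j)\int_{u+ty>\eta_{\max J}}\vartheta(y)\,dy .$$
Hence the $J$-entry of $\YY^{-1}\YY'$ is a fixed linear combination of products $\prod_iT^{J_i}[\varphi_i]$ over partitions of $J$, with symbols of this form. Accordingly, we put
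$$\Phi_J(x,\tau)=\sum_{J_1,\dots,J_d}\ \prod_{i=1}^dF_{J_i}(x,\tau),$$
the sum being over all partitions of $J$, including the trivial one.

In the middle factor of \eqref{fact}, all points lie within $\delta_0(v-u)$ of the midpoint of $(u,v)$. Its entries are therefore $O(\Phi_J(x,(u,v)))$, and it is controlled by Theorem \ref{smooth}. We shall prove that the first bracket is controlled. The third is treated in the same way, with $-t_k$ in place of $t_k$.

Suppressing $x$ where possible, define
$$1+\dd_k(u)=\YY(u,t_k)^{-1}\YY(u,t_{k+1}),\qquad\tau_k(u)=u+t_k(\tfrac12,\tfrac32).$$
For $\dd_k(u)$, the symbols $\varphi_i$ can be taken to be fixed smooth functions of $(\eta-u\one)/t_k$, supported where all coordinates of that vector lie within $4\delta_0$ of $1$. It follows that
\begin{gather}
|d_k^J(u)|\lesssim\Phi_J(x,\tau_k(u)),\label{d1}\\
|d_k^J(u)-d_k^J(\xi)|\lesssim\frac{|u-\xi|}{t_k}\,\Phi_J(x,\tau_k(u))\quad\text{if }|u-\xi|\le\delta_0t_k,\label{d2}
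\end{gather}
and that $d_k^J(\xi)$, as a function of $x$, has spectrum in $\alpha_J\xi+t_k\alpha_J[\frac12,\frac32]$.

We now use the sets $\PP_{\nu,\ell}$ of Section \ref{secsmooth}, with $\mathcal J$ the family of all blocks and with parameter $\eps$. Since all blocks are short, $\lambda_J=\prod_i\lambda_{J_i}$ for every partition of $J$.

\step{Estimates for a single top.}

Let $R$ be a top of $\PP_{\nu,\ell}$. Let $E_{R,k}$ be the union of the intervals $I_P$ over those $P\in\PP_{\nu,\ell}$ with
$$P\le R,\qquad4t_k\le|\omega_P|<8t_k,\qquad\tau_k(\xi_R)\subseteq3\omega_P .$$
Any finitely many of the $\tau_k(\xi_R)$ form $K$ lacunary families. Lemma \ref{forest}(b), with Cauchy--Schwarz for the nontrivial partitions, gives
\begin{equation}\label{Phi}
\big\|1_{E_{R,k}}(x)\Phi_J(x,\tau_k(\xi_R))\big\|_{\ell^{\rho_J}_k}\lesssim\lambda_J1_{I_R}(x).
\end{equation}
Choose $\psi$ as in Lemma \ref{para} so that $\widehat\psi$ has no zero on the intervals $\alpha_J[\frac12,\frac32]$; the derivative of a sufficiently concentrated bump will do. Choose a Schwartz function $\psi^*$ with $\widehat\psi\,\widehat{\psi^*}=1$ on these intervals. Let $g_k^J$ be the restriction of
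$$\psi^*_k*\big(e^{-2\pi i\alpha_J\xi_Rx}d_k^J(\xi_R)\big)$$
to the $t_k^{-1}$-neighbourhood of $E_{R,k}$. Then
\begin{equation}\label{rep}
d_k^J(\xi_R)=e^{2\pi i\alpha_J\xi_Rx}\,\psi_k*g_k^J\quad\text{on }E_{R,k}.
\end{equation}
By \eqref{d1} and \eqref{slow}, $|g_k^J|\lesssim\M(1_{E_{R,k}}\Phi_J(\cdot,\tau_k(\xi_R)))$. Since $\rho_J>1$, the Fefferman--Stein inequality and \eqref{Phi} yield
$$\|g^J\|_{L^s(\ell^{\rho_J})}\lesssim\lambda_J|I_R|^{1/s},\qquad1<s<\infty .$$

With matrix products ordered by increasing $k$, define
$$B_R^J(x)=\lambda_J^{-r_J}\sup\sum_i\Big|\Big(\prod_{k\in\K_i}(1+\dd_k(\xi_R))\Big)^J\Big|^{r_J}.$$
The supremum is over disjoint finite intervals $\K_i$ of integers such that $x\in E_{R,k}$ for all $k\in\K_i$. The entry appearing here is the sum, over partitions of $J$, of $\sum_{k_1<\dots<k_d}\prod_jd_{k_j}^{J_j}(\xi_R)$. When \eqref{rep} is substituted, the exponentials combine into a single factor of modulus one. Since $r_J>\rho_J>1$ and $\rho_{J_j}\le2$, Lemma \ref{para} shows that $\|B_R^J\|_s\lesssim|I_R|^{1/s}$ for all large $s$. As $B^J_R$ is supported in $I_R$, this holds for all $s<\infty$. By Lemmas \ref{forest}(a) and \ref{sum}(a), the function
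$$Z^J_{\nu,\ell}=\lambda_J\Big(2^\ell1_{\Omega_\nu}+\sum_RB_R^J\Big)^{1/r_J}$$
satisfies, for $0<s<\infty$,
$$\|Z^J_{\nu,\ell}\|_s\lesssim\lambda_J2^{\ell/r_J}|\Omega_\nu|^{1/s}=2^{\nu/p_J}2^{-\eps b_J\ell}|\Omega_\nu|^{1/s}.$$
By Lemma \ref{sum}(b), $Z^J=\sum_{\nu,\ell}Z^J_{\nu,\ell}$ satisfies $\|Z^J\|_{p_J}\lesssim1$.

\step{Estimates for the first bracket.}

Fix $x$ and finitely many disjoint intervals $(u_i,v_i)$. The first bracket in \eqref{fact} for $(u_i,v_i)$ is the limit, as $k_-\to-\infty$, of
\begin{equation}\label{chain}
\prod_{k_-\le k<k_i}(1+\dd_k(u_i)),
\end{equation}
where $t_{k_i}\le(v_i-u_i)/2$. In particular $\tau_k(u_i)\subseteq(u_i,v_i)$. It suffices to show that the $J$-entries of \eqref{chain} have $\ell^{r_J}_i$ norm at most a constant times $\sum_{J_1,\dots,J_d}\prod_jZ^{J_j}(x)$, uniformly in $k_-$.

Let $P_{i,k}$ be the tile $P$ with $x\in I_P$, $u_i\in\omega_P$ and $4t_k\le|\omega_P|<8t_k$. Then $P_{i,k+1}\le P_{i,k}$ and $(u_i,u_i+2t_k)\subseteq3\omega_{P_{i,k}}$. If $w(P_{i,k})=0$, then $\dd_k(u_i)=0$. The generation is monotone in $k$, and so is $w$ within a generation. Hence the remaining indices in \eqref{chain} split into \emph{intervals}
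$$\K_i=\K_{i,\nu,\ell}=\{k_-\le k<k_i:\ P_{i,k}\in\PP_{\nu,\ell}\}.$$

Fix $\nu,\ell$ and consider those $i$ for which $\K_i$ is nonempty. Choose a top $R_i$ above $P_{i,\min\K_i}$. It lies above $P_{i,k}$ for every $k\in\K_i$, and $|u_i-\xi_{R_i}|\le16t_{\min\K_i}$. So the interval
$$\K_i'=\{k\in\K_i:\ |u_i-\xi_{R_i}|\le\delta_0t_k\}$$
omits only $O(1)$ elements of $\K_i$. For $k\in\K_i'$ we have $x\in E_{R_i,k}$ and $\xi_{R_i}+t_k\in(u_i,v_i)$. The second fact shows that the sets $\K_i'$ belonging to one and the same top are disjoint. Put
$$\Gamma^J_{i,\nu,\ell}=\max_{k\in\K_i}\Phi_J(x,\tau_k(u_i))+\max_{\K\subseteq\K_i'}\Big|\Big(\prod_{k\in\K}(1+\dd_k(\xi_{R_i}))\Big)^J\Big|,$$
where $\K$ runs over intervals, and put $\Gamma^J_{i,\nu,\ell}=0$ if $\K_i$ is empty. We claim that
\begin{equation}\label{Gamma}
\|\Gamma^J_{i,\nu,\ell}\|_{\ell^{r_J}_i}\lesssim Z^J_{\nu,\ell}(x).
\end{equation}
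For the second term, group the indices $i$ according to $R_i$ and use the definition of $B_R^J$. For the first, choose any $k(i)\in\K_i$. Each number $F_J(x,\tau_{k(i)}(u_i))$ is $O(\lambda_J)$. The shortest of the time intervals of the tiles $P_{i,k(i)}$ contains a point $x'$ with $h(x')\le2^{\nu+1}$. The intervals $\tau_{k(i)}(u_i)$ are disjoint, so by \eqref{slow} these numbers have $\ell^{q_J}$ norm $O(S_J(x'))=O(\lambda_J2^{\ell/q_J})$. Their $\ell^{r_J}$ norm is therefore $O(\lambda_J2^{\ell/r_J})$. H\"older's inequality gives the same bound for $\Phi_J$, and \eqref{Gamma} follows because $x\in\Omega_\nu$.

For $k\in\K_i$ write $\dd_k(u_i)=1_{\K_i'}(k)\dd_k(\xi_{R_i})+\mathbf e_k$. By \eqref{d1} and \eqref{d2}, $\sum_{k\in\K_i}|e_k^J|\lesssim\Gamma^J_{i,\nu,\ell}$. Expand the product over $\K_i$ according to the positions of the factors $\mathbf e_k$. There are at most $n$ of these in a nonzero term, and between them stand products of the kind occurring in the definition of $\Gamma$. Hence
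$$\Big|\Big(\prod_{k\in\K_i}(1+\dd_k(u_i))\Big)^J\Big|\lesssim\sum_{J_1,\dots,J_d}\ \prod_j\Gamma^{J_j}_{i,\nu,\ell}.$$
Finally, \eqref{chain} is the product of these matrices over $(\nu,\ell)$, in some order. Its $J$-entry is thus at most a constant times
$$\sum_{J_1,\dots,J_d}\ \prod_j\sum_{\nu,\ell}\Gamma^{J_j}_{i,\nu,\ell}.$$
H\"older's inequality, the triangle inequality in $\ell^{r_{J_j}}$ and \eqref{Gamma} give the required bound. This proves Theorem \ref{short}.

\section{Proof of Lemma \ref{base}}\label{secbase}

A \emph{packet} on a tile $P$ is a function $\phi$ with spectrum in $3\omega_P$ and $|\phi|\le|I_P|^{-1}\tchi_{I_P}^{10}$. For each $P$ choose a packet $\phi_P$ for which $|\langle f,\phi_P\rangle|$ is at least half of its supremum, and put $a_P=\langle f,\phi_P\rangle$. Write
$$\Delta(P,\xi)=(z_{\omega_P}-\xi)/|\omega_P|,\qquad A'=400(A+1).$$
Given a pair $R=(I_R,\xi_R)$ with $I_R$ dyadic, its \emph{tent} consists of the tiles with $I_P\subseteq I_R$ and $|\Delta(P,\xi_R)|\le A'$. Its \emph{tree} consists of those tiles of the tent with $|\Delta(P,\xi_R)|\ge10$. For a finite set $\QQ$ of tiles and a function $g$, let
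$$\size_g(\QQ)=\sup_R\Big(\frac1{|I_R|}\sum_{P\in\QQ\cap\operatorname{tree}(R)}|I_P||\langle g,\phi_P\rangle|^2\Big)^{1/2}.$$
Note that $|\langle g,\phi_P\rangle|\le\size_g(\QQ)$ for $P\in\QQ$. We use the standard size estimate
\begin{equation}\label{size}
\size_g(\QQ)\lesssim\sup_{P\in\QQ}\inf_{I_P}\M g,
\end{equation}
for which see \cite[Lemma 5.5]{simplex} and the proof in \cite{jams}.\footnote{After modulation by $-\xi_R$, the packets of a tree are smooth bumps of mean zero, $O(1)$ for each dyadic interval. The estimate follows from the weak type $(1,1)$ of their square function and the John--Nirenberg inequality. The decay assumed here is sufficient.} We also need a local form of the usual energy lemma, and include its proof because our conventions differ from those of \cite{jams}.

\begin{lemma}\label{energy}
For $g\in L^2$, finite $\QQ$ and $\lambda>0$, there is a finite family of pairs $R$, each $I_R$ being the time interval of a tile of $\QQ$, with the following properties. The tiles of $\QQ$ outside their tents have $\size_g\lesssim\lambda$, and for every dyadic $I$,
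$$\sum_{I_R\subseteq I}|I_R|\lesssim\lambda^{-2}|I|\sup_{P\in\QQ}\inf_{I_P}\M(|g|^2).$$
\end{lemma}

\begin{proof}
Splitting $\QQ$ into $O(1)$ parts, we may assume that the $3\omega_P$ lie in one grid and that distinct lengths differ by a factor of at least $2A'$. By iteration over dyadic multiples of $\lambda$, it suffices to lower the size from $2\lambda$ to $\lambda$. In the definition of size it is enough to consider intervals $I_R$ which are time intervals of tiles of $\QQ$. Write $e_P=\langle g,\phi_P\rangle$.

Consider the pairs $R$ for which the remaining tiles of the tree with $\Delta(P,\xi_R)>0$ satisfy $\sum|I_P||e_P|^2\ge\lambda^2|I_R|/2$. Select one with $\xi_R$ maximal, call this set of tiles $\mathbf T_R$, remove the whole tent, and repeat. Then do the same for $\Delta<0$, with $\xi_R$ minimal. What is left has size at most $\lambda$. By symmetry we need only count the pairs of the first round.

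Suppose $P\in\mathbf T_R$, $P'\in\mathbf T_{R'}$ and $3\omega_P\subsetneq3\omega_{P'}$. Then $|\Delta(P',\xi_R)|\le2$, so $\xi_R>\xi_{R'}$ and $R$ was selected before $R'$. As $P'$ was not removed with $R$, we have $I_{P'}\cap I_R=\emptyset$. Applying this also to two such tiles $P'$, we see that for fixed $P$ the intervals $I_{P'}$ are disjoint.

Fix $I$ and let $\pi(x)=1+(x-z_I)^2/|I|^2$. For $I_P\subseteq I$, the function $\pi\phi_P$ has spectrum in $3\omega_P$ and is $O(|I_P|^{-1}\tchi_{I_P}^8)$. Let $E=\sum|I_P||e_P|^2$, the sum being over $P\in\mathbf T_R$ with $I_R\subseteq I$. Then
$$E^2\le\|g/\pi\|_2^2\,\Big\|\sum|I_P|e_P\,\pi\phi_P\Big\|_2^2 .$$
Expand the last square. The terms with $\omega_P=\omega_{P'}$ contribute $O(E)$, by Schur's test. By the preceding paragraph, the others contribute at most a constant times
$$\lambda^2\sum_R\sum_{P\in\mathbf T_R}\int_{\R\setminus I_R}\tchi_{I_P}^8\lesssim\lambda^2\sum_R|I_R|\lesssim E .$$
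Hence $\lambda^2\sum_{I_R\subseteq I}|I_R|\lesssim E\lesssim\|g/\pi\|_2^2\lesssim|I|\inf_I\M(|g|^2)$. If the sum is nonempty, then $I$ contains some $I_P$, and the lemma follows.
\end{proof}

We turn to Lemma \ref{base}. Let $\tau$ belong to a lacunary family with base point $\xi$. Decompose a symbol adapted to $\tau$ by a smooth partition of unity at the dyadic scale in $(|\tau|/200,|\tau|/100]$. This bounds $F_f(x,\tau)$ by a constant times a sum of $O(1)$ numbers $|a_P|$, where
\begin{equation}\label{Ci}
x\in I_P,\qquad50\le|\Delta(P,\xi)|\le A'/2
\end{equation}
and $21\omega_P\subseteq\tau$. Therefore
$$S_{f,q}(x)\lesssim\sup\Big(\sum_i\|a\|_{\ell^2(\mathbf C_i)}^q\Big)^{1/q},$$
where the tiles of the finite set $\mathbf C_i$ satisfy \eqref{Ci} with some $\xi=\xi_i$, and $21\omega_P\subseteq\omega_i$ for disjoint intervals $\omega_i$. In particular the $\mathbf C_i$ are disjoint. By monotone convergence we may restrict to a fixed finite set of tiles.

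Assume $f\ne0$ and choose $p_0$ with $q'<p_0<\min(2,p)$. Put $h=(\M_{p_0}f)^p$, so that $\|h\|_1\lesssim\|f\|_p^p$, and define $\Omega_\nu$ and generations as before. Let $\QQ$ consist of our tiles of generation $\nu$. For $\ell\ge1$ split $f=f'+f''$, where $f'$ is the restriction of $f$ to $\{|f|\le2^{\nu/p}2^{\ell/(p_0-1)}\}$, and let $\lambda_\ell=2^{\nu/p}2^{-\ell}$. Each $I_P$ contains a point where $h\le2^{\nu+1}$, and at that point
$$\M f''\lesssim\lambda_\ell,\qquad\lambda_\ell^{-2}\M(|f'|^2)\lesssim2^{\ell p_0'}.$$
Apply \eqref{size} to $f''$ and Lemma \ref{energy} to $f'$. We obtain a family $\mathcal R_\ell$ of pairs, with $I_R\subseteq\Omega_\nu$ and packing constant $O(2^{\ell p_0'})$, such that the union $U_\ell$ of their tents satisfies $\size_f(\QQ\setminus U_\ell)\lesssim\lambda_\ell$. By \eqref{size}, the last bound also holds for $\ell=0$ with $U_0=\emptyset$. So the sets
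$$\QQ_\ell=(\QQ\cap U_{\ell+1})\setminus U_\ell,\qquad\ell\ge0,$$
have size $O(\lambda_\ell)$ and cover all tiles of $\QQ$ with $a_P\ne0$.

Let $P_0$ be a tile of $\mathbf C_i\cap\QQ_\ell$ with the longest time interval, and choose $R\in\mathcal R_{\ell+1}$ whose tent contains it. Then $|\xi_i-\xi_R|\le2A'|\omega_{P_0}|$. By \eqref{Ci}, all tiles of $\mathbf C_i\cap\QQ_\ell$ with $|\omega_P|\ge A'|\omega_{P_0}|$ lie in the tree of $R$. Only $O(1)$ tiles remain. Each of them is in the tent of some $R'\in\mathcal R_{\ell+1}$, and either it is in the tree of $R'$ or else $\xi_{R'}\in21\omega_P\subseteq\omega_i$. For a given $R'$, the second case occurs for at most one $i$. Since the $\mathbf C_i$ are disjoint and $q>2$, we conclude that
$$\sum_i\|a\|^q_{\ell^2(\mathbf C_i\cap\QQ_\ell)}\lesssim\sum_{R\in\mathcal R_{\ell+1}}\Big[\lambda_\ell^q1_{I_R}(x)+\Big(\sum_{P\in\QQ_\ell\cap\operatorname{tree}(R)}|a_P|^21_{I_P}(x)\Big)^{q/2}\Big].$$
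Call the right side $Z_{\nu,\ell}(x)^q$. By the John--Nirenberg inequality, the bracket has $L^t$ norm $O(\lambda_\ell^q|I_R|^{1/t})$ for all $t<\infty$. Lemma \ref{sum}(a) gives
$$\|Z_{\nu,\ell}\|_s\lesssim2^{\nu/p}2^{-\ell(1-p_0'/q)}|\Omega_\nu|^{1/s},\qquad0<s<\infty .$$
Since $p_0'<q$, Lemma \ref{sum}(b) completes the proof.

\section{Proof of Lemma \ref{para}}\label{secpara}

We use two known inequalities. Let $(e_j)$ and $(e_j')$ be finite sequences of dyadic martingale differences, and let $1<s<\infty$. Then
\begin{align}
\Big\|V^r\Big(\sum_{a\le j<b}e_j\Big)\Big\|_s&\lesssim\|e\|_{L^s(\ell^2)},&&r>2,\label{lep}\\
\Big\|V^r\Big(\sum_{a\le j<j'<b}e_je'_{j'}\Big)\Big\|_{s/2}&\lesssim\|e\|_{L^s(\ell^2)}\|e'\|_{L^s(\ell^2)},&&r>1.\label{kzk}
\end{align}
The first is L\'epingle's inequality \cite{lepingle}. The second is due to Do, Muscalu and Thiele \cite{dmtpara}; see also \cite[Theorem 1.1]{kzk}. In both we have used Burkholder's square function inequality on the right side.

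We may assume that the sequences $g^i$ are finitely supported. Let $\mathbb E_j$ denote averaging over dyadic intervals of length $2^{-j}$, and let $\mathbb D_j=\mathbb E_{j+1}-\mathbb E_j$. For $m\in\Z$,
\begin{equation}\label{haar}
|\mathbb D_{\lfloor k/K\rfloor+m}(\psi_k*g)|\lesssim2^{-|m|/3}\M_{3/2}g .
\end{equation}
For $m\ge0$ this follows from the smoothness of $\psi$. For $m<0$, note that $y\mapsto\int_I\psi_k(x-y)\,dx$ is bounded and vanishes outside the $t_k^{-1}$-neighbourhood of $\partial I$, and apply H\"older's inequality.

By multilinearity we may assume that each $g^i$ is supported on one residue class modulo $K$. For fixed $m$, the functions $\mathbb D_{\lfloor k/K\rfloor+m}(\psi_k*g^i_k)$ then form a martingale difference sequence, indexed by $j=\lfloor k/K\rfloor+m$. By \eqref{haar} and the Fefferman--Stein inequality, its $L^s(\ell^2)$ norm is $O(2^{-|m|/3}\|g^i\|_{L^s(\ell^2)})$.

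\step{The case $d=1$.}

For $\rho=2$, apply \eqref{lep} and sum over $m$. We also have
$$\|V^1\Pi\|_s\le\Big\|\sum_k|\psi_k*g_k|\Big\|_s\lesssim\|g\|_{L^s(\ell^1)},$$
by duality and the maximal theorem. Linearizing the choice of intervals and applying complex interpolation gives the cases $1<\rho<2$.

\step{The case $d=2$.}

Fix shifts $m,m'$, let $e,e'$ be the corresponding difference sequences, and put $N=1+|m|+|m'|$. Their contribution to $\Pi_{a,b}$ is the sum of $e_je'_{j'}$ over
$$j\ge a',\qquad j'<b',\qquad j<j'+c,$$
where $a'=a/K+m+O(1)$, $b'=b/K+m'+O(1)$ and $|c|\le N$. When $[a,b)$ runs through a disjoint family, the intervals $[a',b'+N]$ have overlap $O(N)$. Replacing $c$ by $0$ therefore causes errors whose sum over the family is $O(N^2\|e\|_{\ell^2}\|e'\|_{\ell^2})$. For $c=0$, we split the intervals $[a',b')$ into $O(N)$ disjoint families and apply \eqref{kzk}. The resulting bounds are summable in $m,m'$.

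\step{The case $d=3$.}

The sums $\Pi$ formed from consecutive subfamilies of $g^1,g^2,g^3$ satisfy \eqref{chen}, and the triple sum vanishes when $b=a+1$. So the proof of \eqref{sew} applies, with exponents $5/2$, $5/4$ and $5/6$ for blocks of length $1$, $2$ and $3$. The two previous cases and H\"older's inequality bound $\|V^{5/6}\Pi\|_{s/3}$, which dominates $\|V^r\Pi\|_{s/3}$.

\section{Proof of Proposition \ref{sharp}}\label{secsharp}

(i) Let $\phi$ be a Schwartz function with $\phi(0)\ne0$ and spectrum in $\{|\eta|<1/(10n)\}$. Put
$$\widehat{f_j}(\eta)=\sum_{k=1}^N\epsilon_{j,k}\,\widehat\phi\Big(\eta-k-\frac j{n+1}\Big),\qquad\epsilon_{j,k}=\pm1 .$$
We can arrange that $\|f_j\|_{p_j}\lesssim N^{b_j}$, by taking equal signs if $p_j\le2$ and using Khintchine's inequality if $p_j>2$. For $1\le k\le N$ we have $|X_{k,k+1}(x)|=\prod_j|\phi(\alpha_jx)|$. So \eqref{mainest} forces $N^{1/r}\lesssim N^{b_1+\dots+b_n}$.

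(iii) Let $J=\{j,j+1\}$ and let all $\widehat{f_i}$ be compactly supported. Modulating the $f_i$ with $i\notin J$, we can separate and order their spectra so that
$$|T_n^\alpha|=|X^J_{-\infty,\infty}|\prod_{i\notin J}|f_i(\alpha_i\,\cdot)|.$$
By density and Fatou's lemma, the resulting inequality holds for all $f_i\in L^{p_i}$, $i\notin J$. Choose $|f_i(\alpha_i\,\cdot)|=1_{[-N,N]}|X^J_{-\infty,\infty}|^{p_J/p_i}$ and let $N\to\infty$.

(ii) Let $J=\{j,j+1\}$ and take $m_i=1$ for $i\ne j$. The same argument reduces the first assertion to $n=2$. There we use a version of Lacey's example \cite{lacey}; see also \cite[Remark 1.4]{cdo}. Let $\mu\ge0$ be a nonzero smooth function supported in $(-1,1)^2$, away from the diagonal. The symbols $\sum_\omega\pm\mu((\eta-z_\omega\one)/|\omega|)$, summed over finitely many dyadic $\omega\subseteq[0,1)$, satisfy \eqref{mikhlin} uniformly. Take both Fourier transforms equal to $1$ on $[-2,2]$. The term indexed by $\omega$ has modulus $\gtrsim|\omega|^2$ when $|\omega||x|$ is small. Hence the square function of all the terms is $\gtrsim|x|^{1/2}|x|^{-2}$ for large $|x|$. By Khintchine's inequality a uniform bound puts this square function in $L^{p_J}$, so $p_J>2/3$.

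Finally, let $J=\{j,j+1,j+2\}$ and $\alpha_J=0$. Take $f_i$ as in (i) for $i\in J$, and $f_i=\phi$ otherwise. Let $\chi$ be a bump supported in $\{|\eta|<1/(5n)\}$ and equal to $1$ on the spectrum of $\phi$. For $i=j,j+1$ put
$$m_i(\eta,\eta')=\sum_{k=1}^N\pm\chi\Big(\eta-k-\frac i{n+1}\Big)\chi\Big(\eta'-k-\frac{i+1}{n+1}\Big),$$
and let the other symbols be $1$. With signs chosen to cancel the $\epsilon_{i,k}$, the output has modulus $N\prod_i|\phi(\alpha_ix)|$. Hence $N\lesssim N^{b_J}$, and $b_J\ge1$.

\end{document}
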